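\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\newtheorem{corint}[thmint]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\fr}{\mathfrak}
\newcommand{\F}{\mathbb F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}

\title[Sharp stability in positive intermediate Ricci curvature]{A sharp stability theorem for\\ positive intermediate Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider closed, simply connected Riemannian $n$-manifolds with $\Ric_k>0$ and an isometric action of cohomogeneity $c$ and corank $\varrho$. We prove that such a manifold is homotopy equivalent to a compact rank one symmetric space if $n\geq 2k+10^4(c+\varrho+1)^2$. The coefficient $2$ is optimal. When the Euler characteristic is non-zero, no assumption on the corank is needed.
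\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold $M^n$ has \emph{positive $k$-th intermediate Ricci curvature}, written $\Ric_k>0$, if $\sum_{i=1}^k\sec(x,y_i)>0$ for all orthonormal vectors $x,y_1,\dots,y_k$. This is positive sectional curvature for $k=1$ and positive Ricci curvature for $k=n-1$. Suppose that a compact, connected Lie group $G$ acts isometrically and almost effectively on $M$, with principal isotropy group $H$. The \emph{cohomogeneity} and the \emph{corank} of the action are
$$c:=\dim M/G\ ,\qquad \varrho:=\rank G-\rank H\ .$$

Wilking's stability theorem \cite{Wi2} states that a closed, simply connected manifold with $\sec>0$, cohomogeneity $c>0$ and dimension above $18(c+1)^2$ is tangentially homotopy equivalent to a rank one symmetric space. He also indicated an extension to $\Ric_k>0$ \cite[Remark 3, p.~666]{Wi2}. It implies, for instance, that simply connected homogeneous spaces with $\Ric_2>0$ and dimension above $3600$ are diffeomorphic to rank one symmetric spaces (see \cite[Sec 1.1]{DDGR}). Later work on the symmetries of these manifolds concerns mostly torus actions \cite{Mo1,Mo2,KM,KMN} or low dimensions \cite{KSM}.

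The picture is very different once $k$ exceeds $n/2$. There one finds products, and even manifolds of a fixed dimension with unbounded Betti numbers \cite{RW}. For this reason Dom\'inguez-V\'azquez, Gonz\'alez-\'Alvaro and Mouill\'e \cite{DGM} started a systematic search for examples with $k\leq n/2$. They found several infinite series of homogeneous spaces, but apart from the rank one symmetric spaces, $n-2k$ stays bounded along each series. This leaves open whether highly symmetric examples can go substantially below half the dimension. We show that they cannot.

\begin{thmint}\label{A}
Let $M^n$ be a closed, simply connected Riemannian manifold with $\Ric_k>0$ and an isometric action of cohomogeneity $c$ and corank $\varrho$. If
\begin{equation}\label{hyp}
n\ \geq\ 2k+10^4\,(c+\varrho+1)^2\ ,
\end{equation}
then $M$ is homotopy equivalent to $S^n$, $\mathbb{CP}^{n/2}$ or $\mathbb{HP}^{n/4}$. If moreover $c=0$, then $M$ is diffeomorphic to one of these spaces.
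\end{thmint}

The coefficient $2$ cannot be lowered, even for $c=\varrho=0$ (see Subsection \ref{ex}). So, for bounded cohomogeneity and corank, Theorem \ref{A} determines the range of stability up to an additive constant. A non-zero Euler characteristic forces $\varrho\leq c$, and hence we get

\begin{corint}\label{B}
Let $M^n$ be a closed, simply connected Riemannian manifold with $\Ric_k>0$ and $\chi(M)\neq0$, with an isometric action of cohomogeneity $c$. If $n\geq 2k+10^4(2c+1)^2$, then $M$ is homotopy equivalent to $S^n$, $\mathbb{CP}^{n/2}$ or $\mathbb{HP}^{n/4}$.
\end{corint}

In general $\varrho\leq k+c$. This follows from Lemma \ref{corank}, because every isometric torus action has an orbit of dimension at most $k$ \cite{Mo2}. Hence Theorem \ref{A} also contains homotopy stability for fixed $k$ and $c$.

As in \cite{Wi2}, we first find large classical blocks in $H$ and then use them to determine the topology. The difficulty is that every single block may be much smaller than $k$, so that the curvature condition gives no sign on the corresponding directions. The second step holds for any cohomogeneity. Blocks are defined in Subsection \ref{blocks}.

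\begin{thmint}\label{C}
Let $M^n$ be a closed, simply connected Riemannian manifold with $\Ric_k>0$. Let $L=G_1\times\dots\times G_\ell$ act isometrically and almost effectively on $M$, where $G_a$ is $\mathrm{Spin}(m_a)$, $\mathrm{SU}(m_a)$ or $\mathrm{Sp}(m_a)$, and set $f_a=1,2,4$ accordingly. Let $N_a$ be the largest size of a block of $\fr g_a$ in a principal isotropy algebra, and set $r_a:=m_a-N_a$ and $D:=\sum_af_ar_a(2r_a+1)$. If
$$m_a\geq 4r_a+2\ \text{ for all } a\ ,\qquad \sum_af_aN_ar_a\geq k\ ,\qquad n>2k+4D+4\ ,$$
then $M$ is homotopy equivalent to $S^n$, $\mathbb{CP}^{n/2}$ or $\mathbb{HP}^{n/4}$.
\end{thmint}

The blocks come from a maximum principle, which forces commuting Killing fields to have a common zero. For Theorem \ref{C} we take a totally geodesic submanifold of codimension $D$ and construct a principal bundle over it whose projection into $M$ is null-homotopic. The total space of this bundle turns out to be a homology sphere.

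We have not optimized the constant $10^4$, and we do not claim that the homotopy equivalences are tangential. We do not know whether $\varrho$ can be removed from an estimate which is linear in $k$. In particular, \eqref{hyp} never holds for a Lie group acting on itself by left translations.

Section \ref{s2} fixes the notation. Section \ref{s3} studies the principal isotropy algebra, and Section \ref{s4} studies actions with large blocks. Section \ref{s5} contains the proofs of the main results and the examples. An extension result for principal bundles is proved in Appendix \ref{app}.

\section{Preliminaries and notation}\label{s2}

\subsection{Curvature and Killing fields}

By averaging, $\Ric_k>0$ implies $\Ric_l>0$ for $k\leq l\leq n-1$. A map is \emph{$h$-connected} if it is bijective on $\pi_i$ for $i<h$ and surjective on $\pi_h$. We will use Wilking's connectedness lemma in the following form.

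\begin{theo}[{\cite[Thm 2.1 and Remark 2.4]{Wi1}, see also \cite{Mo2}}]\label{conn}
If $M^n$ is closed with $\Ric_k>0$, the inclusion of a closed, embedded, totally geodesic submanifold of codimension $d$ is $(n-2d+2-k)$-connected.
\end{theo}

A Killing field $X$ satisfies $\nabla_XX=-\frac12\nabla|X|^2$ and $\frac12\Hess|X|^2(v,v)=|\nabla_vX|^2-R(v,X,X,v)$. If $Y$ is a Killing field commuting with $X$, then $Y|X|^2=0$, and therefore
\begin{equation}\label{gauss}
R(Y,X,X,Y)=|\nabla_YX|^2-\tfrac14\big\la\nabla|X|^2,\nabla|Y|^2\big\ra\ .
\end{equation}

We fix an $\mathrm{Ad}$-invariant inner product $Q$ on $\fr g$ and regard the elements of $\fr g$ as Killing fields. For a subspace $\fr w\subset\fr g$ with a $Q$-orthonormal basis $(Z_i)$, we set
$$\delta_{\fr w}(p):=\det\big(\la Z_i,Z_j\ra_p\big)\ .$$
If $\delta_{\fr w}(p)>0$ and $(Y_j)$ is a basis of $\fr w$ which is orthonormal at $p$, then $\nabla\log\delta_{\fr w}=\sum_j\nabla|Y_j|^2$ at $p$.

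\subsection{Isometric actions}

We use freely the slice theorem and the principal orbit theorem \cite{Br}. In particular, every isotropy group contains a conjugate of $H$, and $\fr h$ contains no non-zero ideal of $\fr g$. The next fact is standard.

\begin{lem}\label{corank}
For every $p\in M$ one has $\rank G_p-\rank H\leq c$.
\end{lem}

\begin{proof}
By the slice theorem, it suffices to treat an orthogonal representation $V$ of a compact group $J$ with cohomogeneity $c$. If $c=0$, then $V=0$. Otherwise, take $v\neq0$ in a real weight space of a maximal torus. Then $\rank J_v\geq\rank J-1$. The slice representation at $v$ is $\mathbb Rv\oplus V'$, where $V'$ has cohomogeneity $c-1$ and the same principal isotropy group. The claim follows by induction.
\end{proof}

\subsection{Blocks}\label{blocks}

Let $\F\in\{\mathbb R,\mathbb C,\mathbb H\}$. Subspaces of $\F^m$, their dimensions and the maps between them are understood over $\F$. For $W\subset\F^m$, the \emph{block} $\fr b(W)$ is the algebra $\fr{so}(W)$, $\fr{su}(W)$ or $\fr{sp}(W)$, acting trivially on $W^\perp$. Its \emph{size} is $\dim W$. We write $B(W)$ for the corresponding connected subgroup of $\mathrm{Spin}(m)$, $\mathrm{SU}(m)$ or $\mathrm{Sp}(m)$, and $\mathrm U(W)$ for the group of $\F$-linear isometries of $W$.

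If $\dim W\geq2$, then $B(W)$ is the pointwise stabilizer of $W^\perp$. If $\dim W\geq3$, then $W$ is an irreducible real $B(W)$-module with commutant $\F$. If $\dim W\geq5$, then
$$\fr b(\F^m)=\fr b(W)\oplus\fr p(W)\oplus\fr c(W)\ ,\qquad \fr p(W)\simeq\Hom(W^\perp,W)\ ,$$
is the isotypic decomposition under $\fr b(W)$. Here $\fr c(W)$ is the centralizer of $\fr b(W)$, and it preserves $W$.

\begin{lem}\label{maxblock}
Let $\fr k\subset\fr b(\F^m)$ be a subalgebra, and let $\fr b(W)$ be a block in $\fr k$ of maximal size, with $\dim W\geq5$. Then $\fr k\cap\fr p(W)=0$. Moreover, if $\fr b(W')\subset\fr k$ and $\dim W'>\max\{1,\dim W^\perp\}$, then $W'\subset W$.
\end{lem}

\begin{proof}
The submodule $\fr k\cap\fr p(W)$ equals $\Hom(E,W)$ for some $E\subset W^\perp$. Together with $\fr b(W)$ it generates $\fr b(W\oplus E)$, so $E=0$. Thus $\fr k$ preserves $W$. Since $\fr b(W')$ acts irreducibly on $W'$ and trivially on its complement, $W'$ lies in $W$ or in $W^\perp$. The second case is excluded by dimension.
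\end{proof}

\section{Roots and blocks of the principal isotropy algebra}\label{s3}

In this section we assume the hypotheses of Theorem \ref{A} and set $s:=c+\varrho+1$. We fix a point $p_0$ with isotropy group $H$, a maximal torus $T\subset H$ and a maximal torus of $G$ containing $T$. Let $\Delta$ be the set of roots of $G$, let $\fr g_\alpha$ be the real root plane of $\pm\alpha$, and set $\fr m:=\fr h^\perp$. The \emph{weights of $\fr g$} are the restrictions to $\fr t$ of the elements of $\Delta\cup\{0\}$.

\subsection{Free roots}

We write the classical simple ideals of $\fr g$ as $\fr{su}(m)$ or $\fr{sp}(m)$ with $m\geq2$, or $\fr{so}(m)$ with $m\geq7$. Their roots have the usual form $e_i-e_j$, $\pm(e_i+e_j)$, $\pm2e_i$, $\pm e_i$. We introduce one \emph{index} for each coordinate $e_i$ of each classical ideal, one index for each exceptional ideal, and one \emph{auxiliary} index for each ideal $\fr{so}(2l+1)$.

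A linear combination of roots has a \emph{component} at each non-auxiliary index, namely the coefficient of $e_i$ or the part belonging to the exceptional ideal. The \emph{support} of a root consists of the indices at which its component is non-zero. For the short roots $\pm e_i$ of $\fr{so}(2l+1)$, we add the auxiliary index to the support. So every support has at most two elements.

A \emph{short relation} is a sum of at most three roots which vanishes on $\fr t$. The short relations span a space of dimension at most $\varrho$. We choose a basis of this space consisting of short relations; at most $3\varrho$ roots occur in it. Let $S$ consist of the supports of these roots and of the auxiliary indices of their ideals. Then $|S|\leq9\varrho$, and \emph{every short relation has zero components outside $S$}. We call a root \emph{free} if its support is disjoint from $S$.

\begin{lem}\label{free}
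Let $\alpha,\beta\in\Delta$, with $\alpha$ free.
\begin{itemize}
\item[i)] $\alpha|_{\fr t}\neq0$, and no other root has the same restriction to $\fr t$.
\item[ii)] If $\supp\alpha\cap\supp\beta=\emptyset$ and $\beta|_{\fr t}\neq0$, then $(\alpha\pm\beta)|_{\fr t}$ is not a weight of $\fr g$.
\item[iii)] The set $\supp\beta\setminus S$ depends only on $\pm\beta|_{\fr t}$, and it is empty if $\beta|_{\fr t}=0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\beta'$ be zero or a root whose support is disjoint from $\supp\alpha$. Suppose that $\alpha+\beta'-\gamma$ vanishes on $\fr t$ for some $\gamma\in\Delta\cup\{0\}$. We claim that $\gamma=\alpha$.

The components of $\gamma$ and $\alpha$ agree on $\supp\alpha$. This proves the claim unless $\alpha=\pm e_i$ in $\fr{so}(2l+1)$. In that case, all the indices of this ideal lie outside $S$. Hence $\gamma$ is the sum of $\alpha$ and of the part of $\beta'$ in this ideal. That part is zero or a long root not involving $e_i$, and only the first possibility gives a root.

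Taking $\beta'=0$ gives (i), and taking $\beta'=\pm\beta$ gives (ii). Finally, roots with the same restriction have the same components outside $S$, and these vanish if the restriction is zero. An auxiliary index lies outside $S$ only if all the indices of its ideal do. This gives (iii).
\end{proof}

By (i), the root plane of a free root is a whole isotypic component of $T$ in $\fr g$. So it lies either in $\fr h$ or in $\fr m$. By (iii), each non-trivial isotypic component of $T$ in $\fr m$ has a well defined \emph{free support} $\supp\beta\setminus S$.

\subsection{Common zeros of Killing fields}

Let $F$ be the component through $p_0$ of the fixed point set of $T$. It is closed and totally geodesic. For $p\in F$, the $T$-module $T_pM$ is isomorphic to $\fr m\oplus\mathbb R^c$, so its weights are weights of $\fr g$. The roots vanishing on $\fr t$ are supported in $S$, which contains at most $3\varrho$ exceptional indices. Hence
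\begin{equation}\label{dimF}
\dim F\leq c+\varrho+2(9\varrho)^2+240\cdot3\varrho\leq1000\,s^2\ .
\end{equation}

Formula \eqref{gauss} under $\Ric_k>0$ is also behind the local symmetry rank bound of \cite{Mo1}. The next proposition uses it globally, in order to obtain a bound which does not grow with $k$.

\begin{prop}\label{zeros}
Let $\alpha_0,\dots,\alpha_c$ be free roots with pairwise disjoint supports and $\fr g_{\alpha_i}\subset\fr m$. Let $\fr w$ be the sum of the non-trivial isotypic components of $\fr m$ whose free support meets none of the sets $\supp\alpha_i$. Then $\dim\fr w<k$.
\end{prop}

\begin{proof}
Choose $Q$-orthonormal bases $X_i,X_i'$ of $\fr g_{\alpha_i}$ and set $X:=X_0+\dots+X_c$. For $p\in F$, the maps $Y\mapsto Y_p$ and $(Y,v)\mapsto\nabla_vY$ are $T$-equivariant.

\emph{Step 1: $X$ has no zero on $F$.} Suppose that $X_p=0$ with $p\in F$. The vectors $(X_i)_p$ lie in distinct isotypic components, so they all vanish. By $T$-invariance, so do the $(X'_i)_p$. Consider the skew-symmetric operators $A_i:=\nabla X_i$ and $A_i':=\nabla X'_i$ on $T_pM$. The symmetric operator $\Gamma_i:=-A_i^2-A_i'^2$ commutes with $T$, so it preserves $T_pF$.

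Let $i\neq j$. By Lemma \ref{free} (ii), $[\fr g_{\alpha_i},\fr g_{\alpha_j}]=0$, so $A_i,A_i'$ commute with $A_j,A_j'$. For the same reason, the product of an operator of the first pair and one of the second pair vanishes on $T_pF$. Hence $\Gamma_i\Gamma_j=0$ on $T_pF$, and the subspaces $\Gamma_i(T_pF)$ are mutually orthogonal. None of them is zero. Otherwise $X_i$, which is a Jacobi field along each geodesic from $p$, would vanish on all of $F$, whereas $(X_i)_{p_0}\neq0$.

The functions $u_i:=|X_i|^2+|X_i'|^2$ on $F$ satisfy $u_i(\exp v)=\la\Gamma_iv,v\ra+O(|v|^3)$. Therefore $du_0,\dots,du_c$ are linearly independent on a non-empty open subset of $F$. On the other hand, the centralizer of $T$ in $G$ preserves $F$ and each $\fr g_{\alpha_i}$, hence each $u_i$. Its orbit through $p_0$ has codimension $c$ in $F$, so its orbits have codimension at most $c$ on a dense subset of $F$. This is a contradiction.

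\emph{Step 2: the maximum principle.} By Step 1, the function $\delta_{\fr w}/|X|^2$ is smooth on $F$. It is positive at $p_0$, so it attains a positive maximum at some $p\in F$. Since $\delta_{\fr w}$ is $T$-invariant, the vector $\xi:=\nabla\log\delta_{\fr w}(p)$ is tangent to $F$. By maximality, $\xi$ is the component of $\nabla\log|X|^2$ tangent to $F$.

Let $(Y_j)$ be a basis of $\fr w$ which is orthonormal at $p$. Comparing weights by means of Lemma \ref{free} (ii), we get $[X,Y_j]=0$, and also $\nabla_{Y_j}X=0$ and $\la X,Y_j\ra=0$ at $p$. So \eqref{gauss} gives, at $p$,
$$\sum_j\sec(X,Y_j)=-\tfrac14\big\la\nabla\log|X|^2,\xi\big\ra=-\tfrac14|\xi|^2\leq0\ .$$
Since $\Ric_k>0$, this forces $\dim\fr w<k$.
\end{proof}

\subsection{Existence of large blocks}

\begin{prop}\label{cover}
There is a set $S'$ of at most $10s$ indices such that $\fr g_\alpha\subset\fr h$ whenever $\supp\alpha\cap S'=\emptyset$.
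\end{prop}

\begin{proof}
For $i\notin S$, let $d_i$ be the total dimension of the non-trivial isotypic components of $\fr m$ whose free support contains $i$. Then $\sum_id_i\leq2n$. Call $i$ \emph{heavy} if $d_i>n/(4c+4)$. There are fewer than $8(c+1)$ heavy indices.

Take a maximal family of free roots whose root planes lie in $\fr m$ and whose supports are pairwise disjoint and contain no heavy index. If it had $c+1$ members, the corresponding space $\fr w$ would satisfy
$$\dim\fr w\geq n-\dim F-2(c+1)\,\frac n{4c+4}=\frac n2-\dim F\geq k$$
by \eqref{hyp} and \eqref{dimF}. This contradicts Proposition \ref{zeros}. So the family has at most $c$ members.

Let $S'$ be the union of $S$, of the heavy indices and of the supports of the family. Then $|S'|\leq9\varrho+8(c+1)+2c\leq10s$, and the claim follows from maximality.
\end{proof}

\begin{prop}\label{large}
There is a semisimple ideal $\fr l\subset\fr g$ such that the action of the corresponding simply connected group $L$ satisfies the hypotheses of Theorem \ref{C}.
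\end{prop}

\begin{proof}
Let $\rho_a$ be the number of indices of the simple ideal $\fr g_a$ which lie in $S'$. Then $\sum_a\rho_a\leq10s$, and $\rho_a\geq1$ because $\fr g_a\not\subset\fr h$. For a classical ideal $\fr g_a=\fr b(\F_a^{m_a})$, set $\tilde r_a:=3\rho_a$ if $\F_a=\mathbb R$ and $\tilde r_a:=\rho_a$ otherwise. We call $\fr g_a$ \emph{large} if $m_a\geq4\tilde r_a+2$, and we let $\fr l$ be the sum of the large ideals.

In a large ideal, the root planes supported on the coordinates outside $S'$ generate a block of size at least $m_a-\tilde r_a$. This block lies in $\fr h$ by Proposition \ref{cover}. Hence $1\leq r_a\leq\tilde r_a$ and $m_a\geq4r_a+2$. Moreover $f_ar_a(2r_a+1)\leq21\rho_a^2$, so $D\leq2100s^2$. By \eqref{hyp} we get $n>2k+4D+4$.

It remains to estimate $\sum_af_aN_ar_a$. In a large ideal, a block of size $N_a$ has codimension
$$f_aN_ar_a+\dim\mathrm U(\F_a^{r_a})\leq f_aN_ar_a+5\rho_a^2\ .$$
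A classical ideal which is not large has dimension at most $78\rho_a^2$. An exceptional one has dimension at most $248=78+170$. The center of $\fr g$ meets $\fr h$ trivially, so its dimension is at most $\varrho$. Therefore
$$n=c+\dim\fr m\leq c+\varrho+78(10s)^2+170\cdot10s+\sum_af_aN_ar_a\leq 10^4s^2+\sum_af_aN_ar_a\ ,$$
where the sums run over the large ideals. Now \eqref{hyp} gives $\sum_af_aN_ar_a\geq2k$.
\end{proof}

\section{Actions with large blocks}\label{s4}

In this section we assume the hypotheses of Theorem \ref{C}. Notice that $r_a\geq1$ and $N_a\geq3r_a+2\geq5$.

\subsection{A concave function}

By Lemma \ref{maxblock}, for each $p\in M$ there is a unique largest subspace $W_a(p)\subset\F_a^{m_a}$ with $\fr b(W_a(p))\subset\fr l_p$. It depends equivariantly on $p$, and its dimension is at least $N_a$. If $q$ lies in a slice at $p$, then $W_a(q)\subset W_a(p)$. We set
$$B_p:=\prod_aB(W_a(p))\ ,\qquad \fr p_p:=\bigoplus_a\fr p(W_a(p))\ ,$$
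$$M_0:=\{p\in M:\dim W_a(p)=N_a\text{ for all }a\}\ .$$
The summands of $\fr p_p$ are isotypic components of $B_p$ in $\fr l$, so $\fr p_p\cap\fr l_p=0$. The set $M_0$ is open and dense. If $p\in M_0$, the subspaces $W_a$ are constant on a slice at $p$, and $B_p$ fixes this slice pointwise. In particular, $W_a$ is smooth on $M_0$.

The following description of the slices is classical for actions of this type \cite{HH,Da}.

\begin{lem}\label{slice}
As a $B_p$-module, the normal space to the orbit at $p$ is the sum of a trivial module and of $\dim W_a(p)-N_a$ copies of $W_a(p)$ for each $a$. Consequently, the inclusion $M_0\to M$ is $5$-connected.
\end{lem}

\begin{proof}
Take $q\in M_0$ in a slice at $p$. The group $B_q$ fixes the segment from $p$ to $q$. So, as a $B_q$-module, $T_pM\simeq T_qM$ is the sum of a trivial module and of $r_a$ copies of $W_a(q)$ for each $a$.

Hence every weight of $B_p$ on $T_pM$ restricts to $0$ or to some $\pm e_i$ on the maximal torus of $B_q$. The same holds for its images under the Weyl group of $B_p$. The torus of $B(W_a(q))$ involves at least two coordinates, and at least five in the unitary case. So the weight itself is $0$ or $\pm e_i$. It follows that $T_pM$ is the sum of a trivial $B_p$-module and of $r_a$ copies of $W_a(p)$ for each $a$. Exactly $m_a-\dim W_a(p)$ of these copies are tangent to the orbit.

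Finally, $M\setminus M_0$ is a finite union of orbit type strata. By the first claim, each of them has codimension at least $\min_a(N_a+1)\geq6$.
\end{proof}

The next proposition replaces the soul argument which is available when $\sec>0$ (compare \cite{Wi2}).

\begin{prop}\label{soul}
The function $\Phi(p):=\frac12\log\delta_{\fr p_p}(p)$ is smooth and $L$-invariant on $M_0$, and its Hessian is negative definite on the normal spaces to the orbits. Moreover, there is an equivariant deformation retraction $\pi$ of $M_0$ onto a single orbit $L\cdot o$.
\end{prop}

\begin{proof}
Smoothness and invariance are clear. Let $\gamma$ be a short unit speed geodesic through $p\in M_0$, normal to the orbits. It is fixed by $B_p$, and $\fr p_{\gamma(t)}=\fr p_p$. The values at $\gamma(t)$ of the fields in $\fr p_p$ form the non-trivial part $\mathcal E_t$ of the $B_p$-module $T_{\gamma(t)}M$. Parallel transport along $\gamma$ commutes with $B_p$, so $\mathcal E$ is parallel. Its rank is $\sum_af_aN_ar_a\geq k$.

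Define $\mathcal S\in\mathrm{End}(\mathcal E)$ by $\nabla_{\dot\gamma}Y=\mathcal SY$ for $Y\in\fr p_p$. It is symmetric, since
$$\la\mathcal SY,Z\ra-\la Y,\mathcal SZ\ra=\la\nabla_YZ-\nabla_ZY,\dot\gamma\ra=0\ .$$
We have $(\Phi\circ\gamma)'=\Tr\mathcal S$, so the Riccati equation gives
$$(\Phi\circ\gamma)''=-\Tr\mathcal S^2-\Tr\big(R(\cdot,\dot\gamma)\dot\gamma|_{\mathcal E}\big)<0\ .$$

Suppose now that $p_j\in M_0$ and $p_j\to p\notin M_0$. Along a subsequence, $W_a(p_j)$ converges to a subspace $W'_a\subset W_a(p)$, and this inclusion is strict for some $a$. Then $\fr p(W_a')$ meets $\fr b(W_a(p))$ non-trivially, and so $\Phi(p_j)\to-\infty$.

Thus the superlevel sets of $\Phi$ are compact, and all its critical orbits are non-degenerate local maxima. Their basins of attraction for the gradient flow are open and disjoint, and they cover the connected manifold $M_0$. So there is only one critical orbit, and the gradient flow provides $\pi$.
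\end{proof}

From now on we write $W_a:=W_a(o)$. By Lemma \ref{slice} and Proposition \ref{soul}, the orbit $L\cdot o$ is simply connected, so $L_o$ is connected. Let $K$ be the image of $L_o$ in $\prod_a\mathrm U(W_a^\perp)$. Then $K$ is compact and connected, and
$$L\cdot o=V/K\ ,\qquad V:=L/B_o=\prod_a\big\{\text{isometric embeddings }\psi_a:W_a^\perp\to\F_a^{m_a}\big\}\ .$$
If $q\in M_0$ and $\pi(q)=[\psi]$, then the image of $\psi_a$ is $W_a(q)^\perp$, because $L_q\subset L_{\pi(q)}$.

\subsection{A null-homotopic principal bundle}

We choose subspaces
$$R_a=R_a^0\oplus R_a^1\subset W_a\ ,\qquad R_a^0\perp R_a^1\ ,\qquad\dim R_a^0=r_a\ ,\qquad\dim R_a^1=r_a+1\ ,$$
and we set $B':=\prod_aB(R_a)$ and $B'':=\prod_aB(R_a^\perp)$. Let $M'$ be the component through $o$ of the fixed point set of $B'$. Its normal space at $o$ is $\bigoplus_a\Hom(W_a^\perp,R_a)$. So $M'$ is a closed, totally geodesic submanifold of codimension $D$.

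\begin{prop}\label{null}
There is a principal $K$-bundle $\Sigma\to M'$ such that
\begin{itemize}
\item[a)] the composition $\Sigma\to M'\to M$ is null-homotopic;
\item[b)] $\Sigma$ contains a copy of the product $V'$ of the Stiefel manifolds of $r_a$-frames in $R_a^\perp$, and the inclusion of a fiber into $\Sigma$ is null-homotopic.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: pushing $M'$ into $M_0$.} By the Schur Lemma, the normal bundle of $M'$ is $\bigoplus_a\Hom(E_a,R_a)$. Here $E_a$ is a Hermitian $\F_a$-vector bundle of rank $r_a$ with fiber $W_a^\perp$ at $o$, and $B'$ acts through the spaces $R_a$.

Let $P\to M'$ be the bundle of tuples $\varphi=(\varphi_a)$ of isometries $\varphi_a:E_a\to R_a^0$. It is a principal bundle for $\mathsf U:=\prod_a\mathrm U(R_a^0)$. For a small $\varepsilon>0$, define
$$\iota:P\to M\ ,\qquad\iota(\varphi):=\exp(\varepsilon\varphi)\ .$$
This map is homotopic to the projection $P\to M'\subset M$.

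The stabilizer of $q=\iota(\varphi)$ in $B'$ is $\prod_aB(R_a^1)$. Since $\dim R_a^1>r_a$, Lemma \ref{maxblock} gives $R_a^1\subset W_a(q)$. Since $B(W_a(q)\cap R_a)$ fixes $q$, we conclude that $W_a(q)\cap R_a=R_a^1$. In particular $W_a(q)\cap R_a^0=0$. Hence $q\in M_0$. Moreover, $W_a(q)^\perp$ is orthogonal to $R_a^1$ and projects isomorphically onto $R_a^0$.

\emph{Step 2: reducing the structure group.} By Step 1, $\pi(\iota(\varphi))=[\psi]$ with $\psi_a=\psi_a^0+\psi_a'$, where $\psi_a^0:W_a^\perp\to R_a^0$ is invertible and $\psi'_a$ takes values in $R_a^\perp$. For $0\leq t\leq1$, take the isometric factor in the polar decomposition of the injective map $\psi_a^0+t\psi_a'$. This operation commutes with the action of $K$. So it defines a homotopy in $V/K$ from $\pi\circ\iota$ to a map
$$\theta:P\to V_0/K\ ,\qquad V_0:=\prod_a\big\{\text{isometries }W_a^\perp\to R_a^0\big\}\ .$$

Every element of $\mathsf U$ is induced by an element of $B'$ which preserves the spaces $R_a^0$. Since $\pi$ is equivariant, $\theta$ is $\mathsf U$-equivariant. The group $\mathsf U$ acts transitively on $V_0/K$, with stabilizer isomorphic to $K$. Therefore the preimage $\Sigma$ of a point under $\theta$ is a principal $K$-bundle over $M'$. On $\Sigma$, the map $\iota$ is homotopic to $\pi\circ\iota$, hence to the constant map $\theta$. This proves (a).

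\emph{Step 3: the fiber.} The group $B''$ is connected and commutes with $B'$. So it acts on $M'$ and on $P$, and $\iota$ is $B''$-equivariant. Its action on $V$ does not change the maps $\psi_a^0$. Thus $\theta$ is $B''$-invariant, and $B''$ acts on $\Sigma$.

Let $\varphi\in\Sigma$ lie over $o$. Its stabilizer in $B''$ is $\prod_aB(W_a\cap R_a^\perp)$, so its orbit is
$$V'=\prod_a\big\{\text{isometric embeddings }W_a^\perp\to R_a^\perp\big\}\ .$$
The part of this orbit over $o$ is $K\subset\prod_a\mathrm U(W_a^\perp)\subset V'$. By dimension and connectedness, this is the whole fiber of $\Sigma$. Since $\dim R_a^\perp\geq2r_a$, there is $\psi^*\in V'$ such that the image of each $\psi^*_a$ is orthogonal to $W_a^\perp$. The homotopy $\psi\mapsto(\cos t)\psi+(\sin t)\psi^*$, $0\leq t\leq\pi/2$, contracts the fiber inside $V'$. This proves (b).
\end{proof}

\section{Proofs of Theorem \ref{A} and Theorem \ref{C}}\label{s5}

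\subsection{Main results}

\begin{proof}[Proof of Theorem \ref{C}]
We keep the notation of Section \ref{s4}. By Theorem \ref{conn}, the inclusion $M'\to M$ is $h$-connected, where
$$h:=n-2D+2-k>\tfrac n2+4\ .$$
For $i<h$, Proposition \ref{null} shows that both maps in the exact sequence
$$\pi_i(K)\longrightarrow\pi_i(\Sigma)\longrightarrow\pi_i(M')$$
vanish. So $\Sigma$ is $(h-1)$-connected. It is a closed manifold of positive dimension $n-D+\dim K\leq n$, hence it is a homology sphere by Poincar\'e duality.

By Smith's theorem, $\mathbb Z_2\times\mathbb Z_2$ cannot act freely on a homology sphere \cite[Thm III.8.1]{Br}. So $K$ has rank at most one and is not $\mathrm{SO}(3)$. Hence $K$ is trivial, $S^1$ or $S^3$.

If $K$ is trivial, then $M$ is $(h-1)$-connected, and so it is a homotopy sphere.

Otherwise, set $\kappa:=\dim K+1\in\{2,4\}$. The classifying map $M'\to BK$ is $h$-connected. Thus, in degrees less than $h$, the ring $H^*(M;\mathbb Z)$ agrees with $\mathbb Z[x]$, where $\deg x=\kappa$. Choose $j$ with $n/2\leq j\kappa<n/2+4$. By Poincar\'e duality $H^{n-j\kappa}(M;\mathbb Z)\neq0$, so $\kappa$ divides $n$. Moreover, $x^j\cdot x^{n/\kappa-j}$ generates $H^n(M;\mathbb Z)$. Duality also determines the groups in degrees above $n/2$, and we obtain
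$$H^*(M;\mathbb Z)=\mathbb Z[x]/(x^{n/\kappa+1})\ .$$

The bundle $\pi^*V$ is classified by $M_0\simeq V/K\to BK$. This map is an isomorphism on $\pi_\kappa$, because $V$ is $4$-connected. By Proposition \ref{ext} below, it extends up to homotopy to a map $M\to BK$. By Lemma \ref{slice}, the extension is again an isomorphism on $\pi_\kappa$, so it pulls a generator of $H^\kappa(BK;\mathbb Z)$ back to $\pm x$. We deform it into the $n$-skeleton of $BK$, which is $\mathbb{CP}^{n/2}$ or $\mathbb{HP}^{n/4}$. The resulting map is an isomorphism on integral cohomology, hence a homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The first claim follows from Proposition \ref{large} and Theorem \ref{C}.

Assume now that $c=0$. Since $\fr l$ is an ideal of $\fr g$, both $M_0$ and $\Phi$ are $G$-invariant. So $M_0=M$ and $\Phi$ is constant. By Proposition \ref{soul}, $L$ is transitive and $M=V/K$. Then $\dim\Sigma=\dim V-D=\dim V'$, so $\Sigma=V'$.

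This product of Stiefel manifolds is a homology sphere only if $\ell=1$ and $r_1=1$. Hence $M$ is the quotient of the unit sphere of $\F_1^{m_1}$ by a compact, connected group of unit scalars. It is therefore a sphere or a complex or quaternionic projective space.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Since $\chi(M)\neq0$, a maximal torus of $G$ has a fixed point. Lemma \ref{corank} gives $\varrho\leq c$, and Theorem \ref{A} applies.
\end{proof}

\subsection{Optimality of the coefficient $2$}\label{ex}

For $m\geq4$, the following spaces carry homogeneous metrics with $\Ric_k>0$ \cite[Sec 1.2]{DGM}:
$$\begin{array}{l|c|c|c|c}
M&n&k&\varrho&n-2k\\ \hline
\mathrm{SU}(m+1)/\mathrm S(\mathrm U(1)^2\times\mathrm U(m-1))&4m-2&2m-3&0&4\\
\mathrm{Sp}(m+1)/(\mathrm{Sp}(1)^2\times\mathrm{Sp}(m-1))&8m-4&4m-7&0&10\\
W^{4m-1}_{p,q}\ ,\ pq>0&4m-1&2m-3&1&5
\end{array}$$
Here $W^{4m-1}_{p,q}$, with $p,q$ coprime, are the generalized Aloff--Wallach spaces. All these manifolds are simply connected. The first has $b_2=2$, the second has $b_4=2$, and the third is odd-dimensional with $b_2=1$. So none of them is homotopy equivalent to a rank one symmetric space.

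Letting $m\to\infty$, we see that Theorem \ref{A} fails if \eqref{hyp} is replaced by $n\geq(2-\varepsilon)k+C$, for any $\varepsilon>0$ and any $C=C(c,\varrho)$. The first two series have positive Euler characteristic, so the same holds for Corollary \ref{B}. The table also shows that an additive term is necessary.

\appendix

\section{Extending the bundle $\pi^*V$}\label{app}

We use the notation of Section \ref{s4}. The next result is needed only to pass from the cohomology ring to the homotopy type when $K=S^3$.

\begin{prop}\label{ext}
The principal $K$-bundle $\pi^*V\to M_0$ extends to $M$.
\end{prop}

\begin{proof}
Call an $L$-equivariant principal $K$-bundle over an open invariant subset of $M$ \emph{reduced} if $B_q$ acts trivially on the fiber over each point $q$. The bundle $\pi^*V$ is reduced. We extend it as a reduced bundle over one orbit type stratum at a time, in order of increasing isotropy.

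Let $Y\subset M\setminus M_0$ be the next stratum. We identify an invariant tubular neighborhood of $Y$ with its normal bundle $\nu$, so that a reduced bundle is already given on $\nu\setminus Y$. By Lemma \ref{slice}, for $p\in Y$ we have
$$\nu_p=\bigoplus_a\Hom\big(E'_{a},W_a(p)\big)\oplus\nu_p^0\ .$$
Here $B_p$ acts trivially on $\nu_p^0$. The Hermitian spaces $E_a'$ have dimension $\dim W_a(p)-N_a$, so they are not all zero.

The map $(\varphi,w)\mapsto((\varphi_a^*\varphi_a)_a,w)$ identifies $\nu_p/B_p$ with the product $\mathcal C_p$ of $\nu_p^0$ and of the cones of positive semidefinite operators on the spaces $E'_a$. The cones $\mathcal C_p$ form an $L$-equivariant fiber bundle $\mathcal C\to Y$.

The stabilizer of $v=(\varphi,w)$ in $B_p$ is $\prod_aB\big(W_a(p)\cap(\operatorname{im}\varphi_a)^\perp\big)$. Its factors have size at least $N_a$, so it is contained in $B_v$ by Lemma \ref{maxblock}. It therefore acts trivially on the fiber over $v\neq0$. Dividing by $B_p$ over each $p\in Y$, we see that our bundle is the pull-back of an equivariant principal $K$-bundle on $\mathcal C\setminus Y$. On the latter, $B_p$ acts trivially over $\mathcal C_p\setminus\{0\}$.

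The straight line homotopy to the section $((\mathrm{Id})_a,0)$ is an equivariant, fiberwise deformation retraction of $\mathcal C\setminus Y$ onto a copy of $Y$. Equivariantly homotopic maps pull back isomorphic equivariant principal bundles \cite{La}. So the bundle on $\nu\setminus Y$ is isomorphic to the pull-back of an equivariant bundle on $Y$, on whose fiber over $p$ the group $B_p$ acts trivially. Gluing in the pull-back of this bundle to $\nu$, we obtain a reduced extension over $Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Br} \textsc{G.~E. Bredon}, Introduction to Compact Transformation Groups, \emph{Academic Press}, 1972.

\bibitem{Da} \textsc{M. Davis}, Multiaxial Actions on Manifolds, Lecture Notes in Math. \textbf{643}, \emph{Springer}, 1978.

\bibitem{DDGR} \textsc{J. DeVito, M. Dom\'inguez-V\'azquez, D. Gonz\'alez-\'Alvaro, A. Rodr\'iguez-V\'azquez}, \emph{Positive $\Ric_2$ curvature on products of spheres and their quotients via intermediate fatness}, arXiv:2410.18846.

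\bibitem{DGM} \textsc{M. Dom\'inguez-V\'azquez, D. Gonz\'alez-\'Alvaro, L. Mouill\'e}, \emph{Infinite families of manifolds of positive $k^{\rm th}$-intermediate Ricci curvature with $k$ small}, arXiv:2012.11640.

\bibitem{HH} \textsc{W.-C. Hsiang, W.-Y. Hsiang}, \emph{Differentiable actions of compact connected classical groups I}, Amer. J. Math. \textbf{89} (1967), 705--786.

\bibitem{KM} \textsc{L. Kennard, L. Mouill\'e}, \emph{Positive intermediate Ricci curvature with maximal symmetry rank}, arXiv:2303.00776.

\bibitem{KMN} \textsc{L. Kennard, L. Mouill\'e, J. Nienhaus}, \emph{On Hopf's conjecture and positive second intermediate Ricci curvature}, arXiv:2507.16936.

\bibitem{KSM} \textsc{E. Khalili Samani, L. Mouill\'e}, \emph{Positive intermediate Ricci curvature on cohomogeneity one manifolds in low dimensions}, arXiv:2507.17920.

\bibitem{La} \textsc{R.~K. Lashof}, \emph{Equivariant bundles}, Illinois J. Math. \textbf{26} (1982), 257--271.

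\bibitem{Mo1} \textsc{L. Mouill\'e}, \emph{Local symmetry rank bound for positive intermediate Ricci curvatures}, arXiv:1901.05039.

\bibitem{Mo2} \textsc{L. Mouill\'e}, \emph{Torus actions on manifolds with positive intermediate Ricci curvature}, arXiv:2101.05826.

\bibitem{RW} \textsc{P. Reiser, D.~J. Wraith}, \emph{Intermediate Ricci curvatures and Gromov's Betti number bound}, J. Geom. Anal. \textbf{33} (2023).

\bibitem{Wi1} \textsc{B. Wilking}, \emph{Torus actions on manifolds of positive sectional curvature}, Acta Math. \textbf{191} (2003), 259--297.

\bibitem{Wi2} \textsc{B. Wilking}, \emph{Positively curved manifolds with symmetry}, Ann. of Math. \textbf{163} (2006), 607--668.

\end{thebibliography}
\end{document}
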